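\documentclass[a4paper,10pt]{amsart}
\usepackage[a4paper,hmargin=27mm,vmargin=31mm]{geometry}
\usepackage{amsmath,amssymb,hyperref}
\hypersetup{hidelinks}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{claim}{}[theorem]
\renewcommand{\labelenumi}{\arabic{enumi}.}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}

\title[Roots of polynomial congruences]{The rate of equidistribution for roots of polynomial congruences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

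\begin{abstract}
For every irreducible integer polynomial of degree $d\ge2$, we show that the
Weyl sums over its roots to all moduli up to $x$ are at most
$x/(\log x)^{1-o(1)}$. Hooley's theorem of 1964 has $(d-\sqrt d)/d!$ in place of
the exponent $1$. Our estimate allows arbitrary multiplicative weights bounded by
one, and for such sums the exponent $1$ is optimal for every polynomial.
\end{abstract}
\maketitle

\section{Introduction}\label{s1}

Let $f$ be an irreducible element of $\Z[X]$ of degree $d\ge2$. A \emph{root class}
of modulus $n\ge1$ is a pair $\fn=(n,\nu)$ with $\nu\in\Z/n\Z$ and
$f(\nu)\equiv0\pmod n$. By the Chinese Remainder Theorem, two root classes
$\fm,\fn$ with coprime moduli $m,n$ determine a root class $\fm\fn$ of modulus $mn$.
A \emph{weight} is a complex function $\lambda$ on root classes such that
$|\lambda|\le1$, $\lambda(1,0)=1$, and $\lambda(\fm\fn)=\lambda(\fm)\lambda(\fn)$
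for coprime moduli. Examples are the constant $1$, the M\"obius function of the
modulus, and the indicator function obtained by selecting at most one root modulo
each prime power. With $e(t)=\exp(2\pi it)$, the distribution of the roots is
measured by the Weyl sums
\[
 \mathsf W_\lambda(g;x)=\sum_{n\le x}\ \sum_{\substack{\nu\bmod n\\ f(\nu)\equiv0\ (\mathrm{mod}\ n)}}
 \lambda(n,\nu)\,e\!\left(\frac{g(\nu)}n\right),\qquad g\in\Z[X].
\]

In 1964, Hooley (\cite{H64}) proved that the fractions $\nu/n$ are equidistributed
modulo one. For each fixed integer $h\ne0$, his estimate is
\[
 |\mathsf W_1(hX;x)|\le\frac{x}{(\log x)^{\delta_d-o(1)}},
 \qquad\text{where }\delta_d=\frac{d-\sqrt d}{d!}.
\]
Much more is known for quadratic polynomials, whose roots are parametrized by binary
quadratic forms. There Hooley (\cite{H63}) had already saved a power of $x$, and
Duke, Friedlander and Iwaniec (\cite{DFI}) and T\'oth (\cite{Toth}) later proved
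equidistribution to prime moduli. Reducible polynomials were studied by Dartyge and
Martin (\cite{DM}), and pairs of polynomials by Zehavi (\cite{Zehavi}). In 2021,
Kowalski and Soundararajan (\cite{KS}) extended Hooley's theorem to general sets
built by the Chinese Remainder Theorem. In particular, they obtained the
equidistribution of the points $(\nu/n,\dots,\nu^{d-1}/n)$.

For arbitrary degree, the earlier estimates known to us come from cancellation among
the roots of a single modulus, and they remain valid when the inner sum in
$\mathsf W_1$ is replaced by its absolute value. This limits the exponent that they
can give. If $d\ge3$ and $f$ has Galois group $S_d$, then the primes with exactly
one root have density at least $1/3$. The squarefree products of these primes already
contribute $\gg x/(\log x)^{2/3}$ to the sum of absolute values. To go further, one
has to find cancellation between different moduli. We obtain such cancellation in
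every degree, and this determines the best exponent for the weighted sums.

\begin{theorem}\label{t1}
Let $f\in\Z[X]$ be irreducible of degree $d\ge2$, and let $x$ be sufficiently large
in terms of $f$. Let $g\in\Z[X]$ satisfy $1\le\deg g<d$, with all coefficients at most
$H$ in absolute value. Then
\[
 \frac{x}{\log x}\ll\max_\lambda|\mathsf W_\lambda(g;x)|
 \ll\frac{x(\log\log x)^5\log\log(xH)}{\log x},
\]
where the maximum is over all weights and the implied constants depend only on $f$.
In particular,
\[
 \mathsf W_1(hX;x)\ll\frac{x(\log\log x)^6}{\log x}\qquad\text{for }1\le|h|\le x.
\]
\end{theorem}

\begin{corollary}\label{cor}
Let $1\le r<d$. As $(n,\nu)$ runs through the root classes with $n\le x$, the points
$(\nu/n,\dots,\nu^r/n)\in(\mathbb R/\Z)^r$ have discrepancy
$O_f\bigl((\log\log x)^{6+r}/\log x\bigr)$ with respect to boxes.
\end{corollary}

The upper bound in Theorem \ref{t1} is $o(x)$ even for
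$H=\exp\bigl(x^{1/(\log\log x)^6}\bigr)$. The lower bound comes from the prime
moduli and uses a special weight. For the weight $1$ and fixed $g$, one expects a
saving of a power of $x$. We prove neither this nor equidistribution to prime moduli.

\medskip
Section \ref{s2} deduces Theorem \ref{t1} from Lemma \ref{l1}, which bounds a sum
over moduli with four factors. For this we separate two small primes and one large
prime from each modulus. As in the work of Montgomery and Vaughan (\cite{MV}) on
exponential sums with multiplicative coefficients, the weight enters only through its
factorization. Section \ref{s3} contains a count of coincidences modulo primes, in
the manner of Gallagher's larger sieve (\cite{Gallagher}), and a moment bound based on
Karatsuba's argument for sums of reciprocals (\cite{Karatsuba}; see also \cite{BG}).
Section \ref{s4} combines them to give square-root cancellation, on average, over
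short blocks of small primes, and Lemma \ref{l1} follows.

\section{Proof of the main theorem}\label{s2}

We fix $f,g,H,x$ as in Theorem \ref{t1}, together with a weight $\lambda$. Implied
constants may depend on $f$ and on nothing else. The letters $a,b,p,q$ always denote
primes, and the modulus of a root class is denoted by the corresponding Latin letter.
We abbreviate $N<n\le2N$ to $n\sim N$, and we write $\omega_t(n)$ for the number of
distinct primes $q>t$ dividing $n$. For $\fn=(n,\nu)$, let $g(\fn)$ be the integer in
$[0,n)$ congruent to $g(\nu)$ modulo $n$, and put $E(\fn)=e(g(\fn)/n)$.

Let $\rho(n)$ be the number of root classes of modulus $n$. The function $\rho$ is
multiplicative, with $\rho(p)\le d$ and $\rho(p^j)\ll1$ (\cite{Nagell}), so that
$\rho(n)\ll n^{1/4}$. Apart from finitely many primes, $\rho(p)$ counts the prime
ideals of norm $p$ in the field generated by a root of $f$. The classical theory of
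the Dedekind zeta function therefore gives, for $t\ge2$,
\begin{equation}\label{e1}
 \sum_{p\le t}\rho(p)=(1+o(1))\frac t{\log t},\qquad
 \sum_{p\le t}\frac{\rho(p)}p=\log\log t+O(1),\qquad
 t\ll\sum_{n\le t}\rho(n)\ll t.
\end{equation}
We also need the inequality of Halberstam and Richert (\cite{HR}) in the following
form. If $w$ is multiplicative and $0\le w\le\rho$, then
\begin{equation}\label{e2}
 \sum_{n\le t}w(n)\ll\frac t{\log t}\exp\Bigl(\sum_{p\le t}\frac{w(p)}p\Bigr)
 \qquad\text{for }t\ge2.
\end{equation}

Set
\[
 L=\log x,\qquad \ell=\log\log x,\qquad k=\lceil\log\log(xH)\rceil,
\]
and let $z$ be the power of two with $L^2<z\le2L^2$. If $k>L$, the upper bound in
Theorem \ref{t1} follows from \eqref{e1}. For that bound and the lemmas below,
we therefore assume $k\le L$.

Our main tool is the next estimate, whose proof is postponed to Section \ref{s4}.

\begin{lemma}\label{l1}
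Let $U,V,P,M$ be powers of two satisfying
\[
 z\le U\le V,\qquad (2V)^{16}\le P,\qquad \max\{P^2,x^{1/5}\}\le2M\le2x,
\]
and let $\cM$ be a set of root classes with moduli in $(M,2M]$. For $\fm\in\cM$ and a
root class $\fp$ with $p\sim P$ and $p\nmid m$, put
\[
 T(\fm,\fp)=\max_{u,v>0}\,\Biggl|
 \sum_{\substack{\fa,\fb:\ a\sim U,\ b\sim V\\ a<b<u,\ ab\le v,\ \gcd(ab,m)=1}}
 \lambda(\fa)\lambda(\fb)E(\fa\fb\fp\fm)\Biggr|.
\]
Then
\[
 \sum_{\fm\in\cM}\ \sum_{\fp:\ p\sim P,\ p\nmid m}T(\fm,\fp)
 \ll k\,(\#\cM+M^{9/10})\,\frac{UVP}{(\log U\log V)^{1/2}(\log P)^2}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{t1}]
For the lower bound, take the weight which equals $\overline{E(\fp)}$ on the classes
of prime modulus $p\in(x/2,x]$ and vanishes on all other classes of prime power
modulus. Its Weyl sum is $1+\sum_{x/2<p\le x}\rho(p)$, which is $\gg x/L$ by \eqref{e1}.

For the upper bound, we begin by removing two sets of moduli. By \eqref{e1}, the
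moduli divisible by $p^2$ for some $p>z$ contribute at most
\[
 \sum_{p>z}\sum_{j\ge2}\rho(p^j)\sum_{n\le x/p^j}\rho(n)\ll x/z\le x/L.
\]
By \eqref{e1} and \eqref{e2}, the moduli with $\omega_z(n)\le4$ contribute at most
\[
 \ell^4\sum_{n\le x}\rho(n)\ell^{-\omega_z(n)}
 \ll\frac{\ell^4x}L\exp\Bigl(\sum_{p\le z}\frac{\rho(p)}p
   +\frac1\ell\sum_{p\le x}\frac{\rho(p)}p\Bigr)\ll\frac{\ell^5x}L.
\]

Every other modulus $n$ has at least five prime factors above $z$, none of them
repeated. Let $a<b$ be the two smallest of these primes, let $p$ be the third largest,
and write $n=abpm$. The pair $(m,p)$ is then \emph{admissible} in the following sense:
\[
 p>z,\qquad p\nmid m,\qquad \omega_p(m)=2,\qquad q^2\nmid m\ \text{ for all }q>z.
\]
Conversely, let $(m,p)$ be admissible, and let $u(m,p)$ be the least prime factor of
$mp$ above $z$. The moduli $n\le x$ giving rise to $(m,p)$ are exactly the products
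$abpm$ with
\begin{equation}\label{e3}
 z<a<b<u(m,p)\qquad\text{and}\qquad ab\le x/(mp).
\end{equation}
The four factors are pairwise coprime, so each root class of modulus $n$ is uniquely
a product $\fa\fb\fp\fm$. Since $m>p^2$ and $abp<p^3$, we have $n\le m^{5/2}$. The
terms with $m\le x^{1/5}$ thus contribute $O(x^{1/2})$, and we remove them as well.

For powers of two $U,V,P,M$, let $\Sigma(U,V,P,M)$ be the sum of
$\lambda(\fn)E(\fn)$ over the remaining terms with $a\sim U$, $b\sim V$, $p\sim P$ and
$m\sim M$. This sum is empty unless
\begin{equation}\label{e4}
 z\le U\le V\le P,\qquad \max\{P^2,x^{1/5}\}\le2M,\qquad UVPM\le x.
\end{equation}

\begin{claim}\label{c1}
Assume \eqref{e4}. Then
\[
 \Sigma(U,V,P,M)\ll\frac{\ell^3\,UVPM}{L\log P}\cdot
 \begin{cases}
 k(\log U)^{-1/2}(\log V)^{-3/2},&\text{if }(2V)^{16}\le P,\\
 (\log U)^{-1}(\log P)^{-1},&\text{if }(2V)^{16}>P.
 \end{cases}
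\]
\end{claim}

\begin{proof}[Proof of \ref{c1}]
Let $\cM$ consist of the root classes $\fm$ such that $m\sim M$,
$\omega_{2P}(m)\le2$, and $m$ has no prime factor in $(z,V]$. By admissibility and
\eqref{e3}, every $\fm$ occurring in $\Sigma(U,V,P,M)$ lies in $\cM$. Define
$w(m)=\rho(m)\ell^{-\omega_{2P}(m)}$ if $m$ has no prime factor in $(z,V]$, and
$w(m)=0$ otherwise. This function is multiplicative, and $\log M\gg L$. Hence
\eqref{e1} and \eqref{e2} give
\begin{equation}\label{e5}
 \#\cM\le\ell^2\sum_{m\le2M}w(m)
 \ll\frac{\ell^2M}L\cdot\log z\cdot\frac{\log P}{\log V}
 \ll\frac{\ell^3M\log P}{L\log V}.
\end{equation}

Suppose that $(2V)^{16}\le P$. For fixed $\fm$ and $\fp$, we take out the factor
$\lambda(\fm)\lambda(\fp)$. By \eqref{e3}, the remaining sum over $\fa,\fb$ has absolute
value at most $T(\fm,\fp)$. The first bound now follows from Lemma \ref{l1} and
\eqref{e5}, because $M^{9/10}\ll M/L$.

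Suppose that $(2V)^{16}>P$. Then $\log V\gg\log P$, and so
$\#\cM\ll\ell^3M/L$. By \eqref{e1}, there are
$O\bigl(UVP/(\log U\log V\log P)\bigr)$ choices of $(\fa,\fb,\fp)$. Counting the
terms gives the second bound.
\end{proof}

It remains to sum over the powers of two satisfying \eqref{e4}. For fixed $U,V,P$,
the sum of $UVPM$ over $M$ is at most $2x$. We also have
\[
 \sum_{U\le V}\frac1{(\log U)^{1/2}}\ll(\log V)^{1/2}
 \qquad\text{and}\qquad
 \sum_{W\le x}\frac1{\log W}\ll\ell,
\]
where $U$ and $W$ run through powers of two that are at least $z$. The first case of
\ref{c1} therefore contributes
\[
 \ll\frac{k\ell^3x}L\sum_{V,P\le x}\frac1{\log V\log P}\ll\frac{k\ell^5x}L.
\]
In the second case, there are $O(\log P)$ values of $V$ for each $P$, so the
contribution is
\[
 \ll\frac{\ell^3x}L\sum_{U,P\le x}\frac1{\log U\log P}\ll\frac{\ell^5x}L.
\]
Together with the removed terms, this gives $\mathsf W_\lambda(g;x)\ll k\ell^5x/L$,
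which is the asserted upper bound.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By \eqref{e1}, the number of points is $\gg x$. The Erd\H{o}s--Tur\'an--Koksma
inequality (\cite[Theorem 1.21]{DT}) bounds their discrepancy by a constant multiple of
\[
 \frac1L+\frac1x\sum_{\substack{h\in\Z^r\setminus\{0\}\\ |h_1|,\dots,|h_r|\le L}}
 \frac{|\mathsf W_1(h_1X+\dots+h_rX^r;x)|}{\prod_{i=1}^r\max\{1,|h_i|\}}.
\]
Each Weyl sum here is $O(\ell^6x/L)$ by Theorem \ref{t1}, and the reciprocals of the
denominators sum to $O(\ell^r)$.
\end{proof}

\section{Estimates for residues modulo a prime}\label{s3}

In a fraction $\overline r/s$, the symbol $\overline r$ stands for an inverse of $r$
modulo $s$. For root classes $\fm,\fc$ with coprime moduli, we define
$y(\fm,\fc)\in\Z/c\Z$ by
\begin{equation}\label{e6}
 m\,y(\fm,\fc)\equiv g(\fc)-g(\fm)\pmod c.
\end{equation}
The phases can be expressed through these residues.

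\begin{lemma}\label{l2}
If the root classes $\fc,\fp,\fm$ have pairwise coprime moduli, then
\[
 E(\fc\fp\fm)=e\!\left(\frac{y(\fm,\fp)\,\overline c}p\right)
 e\!\left(\frac{y(\fm,\fc)\,\overline p}c\right)+O\!\left(\frac1p\right).
\]
\end{lemma}

\begin{proof}
The integer $g(\fc\fp\fm)$ is congruent to $g(\fc)$, $g(\fp)$ and $g(\fm)$ modulo
$c$, $p$ and $m$, respectively. Hence $g(\fc\fp\fm)=g(\fm)+mt$ for an integer $t$ with
$t\equiv y(\fm,\fp)\pmod p$ and $t\equiv y(\fm,\fc)\pmod c$. As $0\le g(\fm)<m$,
we get $E(\fc\fp\fm)=e(t/(cp))+O(1/p)$. Now use
$1/(cp)\equiv\overline c/p+\overline p/c\pmod1$.
\end{proof}

The next lemma shows that $y(\fm,\fp)$ is spread over the residues modulo $p$ when
$\fm$ varies in any large set. The irreducibility of $f$ and the condition on
$\deg g$ are essential here.

\begin{lemma}\label{l3}
Let $P\ge2$ and $P^2\le2M\le2x$. Let $\cC$ be a set of at least $M^{3/4}$ root classes
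with moduli in $(M,2M]$. For each root class $\fp$ and each $y\in\Z/p\Z$, put
\[
 R(\fp,y)=\#\{\fm\in\cC:p\nmid m,\ y(\fm,\fp)=y\}.
\]
Then
\[
 \sum_{\fp:\ p\sim P}\ \sum_{y\bmod p}R(\fp,y)^2\ll(\#\cC)^2\log(xH).
\]
\end{lemma}

\begin{proof}
The left side counts the triples $(\fm,\fm',\fp)$ with $\fm,\fm'\in\cC$, $p\sim P$,
$p\nmid mm'$ and $y(\fm,\fp)=y(\fm',\fp)$. By \eqref{e6}, each of them satisfies
\begin{equation}\label{e7}
 r\,g(\fp)\equiv s\pmod p,\qquad\text{where }r=m'-m\text{ and }s=m'g(\fm)-m\,g(\fm').
\end{equation}

There are $O(M^{1/4}\#\cC)$ pairs $(\fm,\fm')$ with $m=m'$, since
$\rho(m)\ll m^{1/4}$. There are $O(M^{1/2})$ classes $\fp$ in all. These pairs
therefore account for $O(M^{3/4}\#\cC)=O((\#\cC)^2)$ triples.

Now fix a pair with $m\ne m'$. The polynomial $G=rg-s$ has degree between $1$ and
$d-1$, and its coefficients are $O(x^2H)$. Since $f$ is irreducible of degree $d$,
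the resultant $D$ of $f$ and $G$ is a nonzero integer, and $D\ll(x^2H)^d$. If
$\fp=(p,\nu)$ satisfies \eqref{e7}, then $\nu$ is a common root of $f$ and $G$ modulo
$p$. As $D$ lies in the ideal of $\Z[X]$ generated by $f$ and $G$, this forces
$p\mid D$. So there are $O(\log(xH))$ possible primes $p$, each with at most $d$
root classes. Summing over the pairs completes the proof.
\end{proof}

We also need a high moment of a short sum of reciprocals, taken over all residues
modulo $p$.

\begin{lemma}\label{l4}
Let $\cA,\cB$ be nonempty finite sets of primes which are either equal or disjoint.
Put $A=\#\cA$ and $B=\#\cB$, and let $Q$ be the product of the primes in
$\cA\cup\cB$. If $p>2kQ$ and $|\gamma(a,b)|\le1$ for all $a,b$, then
\[
 \sum_{y\bmod p}\,\Biggl|\sum_{\substack{a\in\cA,\ b\in\cB\\ a\ne b}}
 \gamma(a,b)\,e\!\left(\frac{y\,\overline{ab}}p\right)\Biggr|^{2k}
 \le p\,\bigl(6k\sqrt{AB}\bigr)^{2k}.
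\]
\end{lemma}

\begin{proof}
Put $\varepsilon_i=1$ for $i\le k$ and $\varepsilon_i=-1$ for $k<i\le2k$. By
orthogonality, the left side is at most $pJ$, where $J$ counts the sequences
$(a_i,b_i)_{i\le2k}$ in $\cA\times\cB$ with $a_i\ne b_i$ and
$\sum_i\varepsilon_i\overline{a_ib_i}\equiv0\pmod p$. For such a sequence, the integer
$\sum_i\varepsilon_iQ/(a_ib_i)$ is divisible by $p$ and has absolute value at most
$2kQ<p$. Hence
\[
 \sum_{i=1}^{2k}\varepsilon_i\frac Q{a_ib_i}=0.
\]
If a prime $q$ occurred exactly once among $a_1,b_1,\dots,a_{2k},b_{2k}$, then exactly
one term of this sum would not be divisible by $q$, which is impossible. So every
prime that occurs does so at least twice.

For $j\ge1$, a set with $N$ elements has at most $(3jN)^j$ sequences of length $2j$
taking at most $j$ distinct values. Indeed, their number is at most
$\binom Njj^{2j}\le(3jN)^j$ if $N\ge j$, and at most $N^{2j}\le(jN)^j$ if $N<j$.
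If $\cA$ and $\cB$ are disjoint, we apply this with $j=k$ to $(a_i)$ and to $(b_i)$,
and find $J\le(3kA)^k(3kB)^k$. If $\cA=\cB$, we apply it with $j=2k$ to the combined
sequence, and find $J\le(6kA)^{2k}$. Either way, $J\le(6k\sqrt{AB})^{2k}$.
\end{proof}

\section{Proof of Lemma \ref{l1}}\label{s4}

We cut the ranges of $a$ and $b$ into blocks whose products are small powers of $P$.
Once $\fm$ is fixed modulo these products, the sum over a pair of blocks depends on
$\fm$ essentially only through $y(\fm,\fp)$. Lemma \ref{l3} then lets us compare its
average with the moment in Lemma \ref{l4}.

\begin{proof}[Proof of Lemma \ref{l1}]
For $W\in\{U,V\}$, put
\[
 s_W=\left\lfloor\frac{\log P}{16\log(2W)}\right\rfloor.
\]
Since $(2W)^{16}\le P$, we have $s_W\ge1$ and $\log P\ll s_W\log W\ll\log P$.
Partition the primes in $(W,2W]$ into blocks of $s_W$ elements, allowing one smaller
block. If $U=V$, we use the same partition twice. Because $W\ge z\ge\log P$, the
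number of blocks is $O(W/(s_W\log W)+1)=O(W/\log P)$. Therefore
\begin{equation}\label{e8}
 \sum_{\text{blocks }\cA\subset(W,2W]}\sqrt{\#\cA}
 \ll\frac{W\sqrt{s_W}}{\log P}\ll\frac W{(\log W\log P)^{1/2}}.
\end{equation}

Fix blocks $\cA\subset(U,2U]$ and $\cB\subset(V,2V]$, of sizes $A$ and $B$. They are
equal or disjoint, and $A,B\le L/16$. Define $T_{\cA,\cB}(\fm,\fp)$ like
$T(\fm,\fp)$, with the additional conditions $a\in\cA$ and $b\in\cB$. By \eqref{e1},
there are at most $\Pi=C P/\log P$ root classes $\fp$ with $p\sim P$, where $C\ge1$
depends only on $f$.

\begin{claim}\label{c2}
We have
\[
 \sum_{\fm\in\cM}\ \sum_{\fp:\ p\sim P,\ p\nmid m}T_{\cA,\cB}(\fm,\fp)
 \ll k\sqrt{AB}\,(\#\cM+M^{9/10})\,\Pi.
\]
\end{claim}

\begin{proof}[Proof of \ref{c2}]
Let $Q$ be the product of the primes in $\cA\cup\cB$. The choice of $s_U$ and $s_V$
gives $Q\le P^{1/8}$. Since $P\ge z^{16}$ and $k\le L$, every prime $p\sim P$ exceeds
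$2kQ$.

Partition $\cM$ into \emph{cells} according to the residues of $m$ and $g(\fm)$ modulo
$Q$. The number of cells is at most $Q^2\le(2M)^{1/8}$. Hence the cells with fewer
than $M^{3/4}$ elements contain $O(M^{7/8})$ classes altogether. For these classes we
use the trivial bound $T_{\cA,\cB}(\fm,\fp)\le d^2AB\le d^2L\sqrt{AB}$. As
$2M\ge x^{1/5}$, their total contribution is
\begin{equation}\label{e9}
 \ll L\sqrt{AB}\,M^{7/8}\,\Pi\ll\sqrt{AB}\,M^{9/10}\,\Pi.
\end{equation}

Now let $\cC$ be a cell with $N\ge M^{3/4}$ elements, and let $\fm\in\cC$. For
$p\sim P$, $a\in\cA$ and $b\in\cB$ with $a<b$ and $\gcd(ab,m)=1$, put
\[
 \gamma_p(a,b)=\sum_{\fa,\fb}\lambda(\fa)\lambda(\fb)\,
 e\!\left(\frac{y(\fm,\fa\fb)\,\overline p}{ab}\right),
\]
where $\fa$ and $\fb$ run through the root classes of moduli $a$ and $b$. For the other
pairs $(a,b)$, put $\gamma_p(a,b)=0$. Then $|\gamma_p(a,b)|\le d^2$. When $a<b$, the
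product $ab$ divides $Q$. By \eqref{e6}, both the condition $\gcd(ab,m)=1$ and the
residue $y(\fm,\fa\fb)$ are then determined by the cell. Thus $\gamma_p$ is the same
for all $\fm\in\cC$. For $y\in\Z/p\Z$, define
\[
 \Phi_p(y)=\max_{u,v>0}\,\Biggl|
 \sum_{\substack{a\in\cA,\ b\in\cB\\ a<b<u,\ ab\le v}}
 \gamma_p(a,b)\,e\!\left(\frac{y\,\overline{ab}}p\right)\Biggr|.
\]
We apply Lemma \ref{l2} with $\fc=\fa\fb$. The errors add up to $O(AB/P)=O(1)$, and so
\begin{equation}\label{e10}
 T_{\cA,\cB}(\fm,\fp)\le\Phi_p\bigl(y(\fm,\fp)\bigr)+O(1)
 \qquad\text{for }\fm\in\cC,\ p\sim P,\ p\nmid m.
\end{equation}

As $u$ and $v$ vary, the conditions $b<u$ and $ab\le v$ select at most
$(B+1)(AB+1)\le L^3$ different subsets of $\cA\times\cB$. We bound $\Phi_p(y)^{2k}$ by
the sum of the $2k$-th powers belonging to these subsets, and apply Lemma \ref{l4} to
each of them. This gives
\begin{equation}\label{e11}
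 \sum_{\fp:\ p\sim P}\ \sum_{y\bmod p}\Phi_p(y)^{2k}
 \le2P\,\Pi L^3\bigl(6d^2k\sqrt{AB}\bigr)^{2k}.
\end{equation}

Let $R(\fp,y)$ be as in Lemma \ref{l3}. In the next formulas, all sums are over the
pairs $(\fp,y)$ with $p\sim P$ and $y\in\Z/p\Z$. We have $\sum R(\fp,y)\le N\Pi$, and
H\"older's inequality gives
\[
 \sum R(\fp,y)\Phi_p(y)
 \le\Bigl(\sum R(\fp,y)\Bigr)^{1-\frac1k}
    \Bigl(\sum R(\fp,y)^2\Bigr)^{\frac1{2k}}
    \Bigl(\sum\Phi_p(y)^{2k}\Bigr)^{\frac1{2k}}.
\]
Inserting Lemma \ref{l3} and \eqref{e11}, we find
\[
 \sum R(\fp,y)\Phi_p(y)
 \ll k\sqrt{AB}\,N\Pi\left(\frac{PL^3\log(xH)}\Pi\right)^{\frac1{2k}}
 \ll k\sqrt{AB}\,N\Pi.
\]
The last step holds because $P/\Pi\le L\le\log(xH)\le\exp(k)$. In view of \eqref{e10},
the cell $\cC$ contributes $O(k\sqrt{AB}\,N\Pi)$. Summing over the cells and adding
\eqref{e9} proves \ref{c2}.
\end{proof}

The triangle inequality gives $T(\fm,\fp)\le\sum_{\cA,\cB}T_{\cA,\cB}(\fm,\fp)$.
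We sum \ref{c2} over all pairs of blocks and use \eqref{e8} for $W=U$ and $W=V$.
The result is
\[
 \sum_{\fm\in\cM}\ \sum_{\fp:\ p\sim P,\ p\nmid m}T(\fm,\fp)
 \ll k\,(\#\cM+M^{9/10})\,\frac P{\log P}\cdot
 \frac U{(\log U\log P)^{1/2}}\cdot\frac V{(\log V\log P)^{1/2}},
\]
which is the bound stated in Lemma \ref{l1}.
\end{proof}

\end{document}
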